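# On the Unstable Manifolds of the 2D Euler Equations: Nondegeneracy, Escape, and Growth of the Vorticity Gradient

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the global behavior of the unstable manifolds of shear flows for the two-dimensional Euler equation on a flat torus. If the vorticity profile is not constant on any interval, the unstable manifold has no nontrivial intersection with the stable manifold of any shear flow. If the profile is a Morse function, every nontrivial orbit on the unstable manifold tends to infinity in $H^3$. For a Kolmogorov flow with a primitive wave vector, we assume only $L^2$ convergence in the past. We then prove that the cross-stream velocity does not tend to zero in the energy norm, and that the vorticity gradient is unbounded. This answers, for shear flows, Li's question on figure eight structures, and disproves the heteroclinics conjecture of Lan and Li.

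## I. Introduction

In [1], Li studied the spectrum of the 2D Euler equation linearized at the Kolmogorov flow $\Omega^*=\Gamma e^{ip\cdot X}+\mathrm{c.c.}$ He found a quadratic invariant, and used it to trace all instability to the lattice points in the disk $|k|\le |p|$. His motivation was nonlinear: the large vortices of two-dimensional turbulence were to be understood through unstable manifolds. The paper ends by asking whether these manifolds are degenerate, that is, whether they come back and form figure eights like the separatrices of an integrable system. In [2], Lan and Li conjectured that they come back (see also [3]).

**Heteroclinics Conjecture.** *In $H^\ell(\mathbb T^2)$, $\ell\ge3$, every fixed point $\Omega$ with an unstable eigenvalue is joined to $-\Omega$ by a pair of heteroclinic cycles.*

The local theory is now well developed. The unstable eigenvalues of $\Omega^*$, first studied by Meshalkin and Sinai [4], were counted in [5], [6]. In [7], Lin and Zeng constructed finite-dimensional local stable and unstable manifolds for linearly unstable shear flows. We know of no result on the fate of an orbit after it leaves the local unstable manifold.

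There is also a large literature on irreversibility. Nadirashvili [8] found wandering solutions, and Kiselev and Šverák [9] found solutions with double exponential gradient growth. Drivas, Elgindi and Jeong [10] proved filamentation near stable flows. Enciso, Fernández and Nualart [11] proved non-return near certain equilibria with discontinuous vorticity. In [12], Alazard and Said proved that the vorticity gradient is unbounded for a dense $G_\delta$ set of data. These results concern designed data, generic data, or neighborhoods of stable flows. They do not decide what happens on a given finite-dimensional manifold of orbits which leave the perturbative regime.

In this paper we prove four results about all such orbits.

1. There are no homoclinic or heteroclinic orbits between shear flows which converge exponentially at both ends, unless the profile has a flat piece (Theorem III.1).
2. For a Morse profile, every nontrivial orbit on the unstable manifold tends to infinity in $H^3$ (Theorem IV.1). So it cannot connect in $H^3$ to any steady state, periodic orbit or other bounded invariant set.
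3. An orbit leaving a Kolmogorov flow with primitive $p$ does not converge, even weakly, to a flow parallel to it. No rate of convergence is assumed. In particular the Heteroclinics Conjecture is false (Theorem V.1).
4. Along every such orbit, $\|\nabla\Omega(t)\|_\infty$ is unbounded (Theorem VI.1).

We now describe the methods. The starting point is the rotation virial of Alazard and Said [12], which says that the vorticity-weighted mean of the polar angle of the Lagrangian deformation increases. We use a version for a single material direction field. On an unstable manifold there is a distinguished such field, tangent to the level curves of the vorticity, and the virial becomes a Liapunov function of the shape of these curves. The resulting rigidity argument is modeled on that of E. Hopf [13], in the form given by Bialy and Polterovich [14].

For Kolmogorov flows we add Li's invariant, which is also conserved by the nonlinear equation. It forces every approach to $\Omega^*$ to be exponential. The definiteness of such forms on center subspaces is the theme of [15]. To reach the gradient, we compare the rotation of tangent vectors with that of pairs of particles, an idea taken from Gambaudo and Ghys [16].

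We end this section with preliminaries. Let $\mathbb T^2=\mathbb R^2/\mathbb L$ be any flat torus, and $X=(x,y)$. The equation is

$$\partial_t\Omega+u\cdot\nabla\Omega=0,\qquad u=(-\Psi_y,\Psi_x),\qquad \Delta\Psi=\Omega,\qquad \int\Omega\,dX=0. \tag{I.1}$$

A *solution* always has Hölder continuous initial vorticity. It is then global, its flow maps $\Phi_t$ are area-preserving $C^1$ diffeomorphisms, $\Omega(t)\circ\Phi_t=\Omega(0)$, and $H^3$ regularity is propagated [17]. We write $A=\nabla u$, $A_{ij}=\partial_ju_i$, and $\|\cdot\|_q$ for the $L^q$ norm. Quantities attached to particles are regarded as functions of the label or of the current position, as convenient.

**Proposition I.1 (Winding Identity).** *Let $\zeta$ be a continuous vector field without zeros. Let $\tau=(\cos\theta,\sin\theta)$ be the direction of $\nabla\Phi_t\,\zeta$, with $\theta$ continuous in time along particles. Then*

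$$\int\Omega(0,X)\,[\theta(t_2,X)-\theta(t_1,X)]\,dX=\int_{t_1}^{t_2}D(t)\,dt,\qquad D=\int|A\tau|^2\,dX. \tag{I.2}$$

*Moreover, pointwise,*

$$|\Omega\sin\theta|\le|\nabla u_2|+|A\tau|. \tag{I.3}$$

Proof: Put $n=(-\sin\theta,\cos\theta)$ and $A\tau=\alpha\tau+\beta n$. Then $\dot\theta=\beta$. Since $A$ has trace zero and $A_{21}-A_{12}=\Omega$, its matrix in the frame $(\tau,n)$ is

$$\begin{pmatrix}\alpha&\beta-\Omega\\ \beta&-\alpha\end{pmatrix}.$$

Hence $\Omega\dot\theta=|A\tau|^2+\det A$. As $\det A$ is a divergence, (I.2) follows. Also $A=-\Omega\,\tau n^T+E$, where $E$ is symmetric with norm $|A\tau|$. Applying $A^T$ to $e_2$ gives (I.3). $\Box$

Averaging (I.2) over constant unit vectors $\zeta$ gives the virial of [12].

Section II sets up the problem. Section III excludes connecting orbits, and Section IV treats growth in $H^3$. Sections V and VI are devoted to Kolmogorov flows. Section VII concludes.

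## II. The Formulation of the Problem

A *shear flow* is a smooth vorticity depending on one linear coordinate. After a rotation it is $g(y)$, and $\mathbb L$ is generated by $(l,0)$ and $(l',H)$. Thus $y$ is defined modulo $H$, and its level sets are circles of length $l$.

**Definition II.1 (Stable and Unstable Manifolds).** A solution lies on $W^u(g)$ if $\|\Omega(t)-g\|_2\le Ce^{-\mu|t|}$ for $t\le0$, with some $C,\mu>0$. The set $W^s(g)$ is defined likewise, with $t\ge0$.

These sets contain the manifolds of [7]. The symmetry $\Omega(t)\mapsto-\Omega(-t)$ turns each statement on $W^u$ into one on $W^s$. Below, $C$, $c$ and $\mu$ denote positive constants which may change from line to line.

**Lemma II.1 (The Asymptotic Coordinate).** *Let $\Omega$ lie on $W^s(g)$ or $W^u(g)$, and take limits as $t\to+\infty$ or $t\to-\infty$ respectively. Then $y\circ\Phi_t$ converges in $C^1$ to a map $Y$, and $\Omega(0)=g(Y)$. The field $\zeta=(Y_y,-Y_x)$ satisfies $\nabla\Phi_t\,\zeta\to e_1$ uniformly. In particular $\zeta$ has no zeros.*

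Proof: We treat $t\to+\infty$. The difference $\eta=\Omega-g$ is bounded, so it decays exponentially in $L^4$. Therefore $\|u_2\|_\infty$ decays exponentially, and $y\circ\Phi_t$ converges uniformly, at an exponential rate, to some $Y$. Since $\|\Omega(0)-g(y\circ\Phi_t)\|_2\to0$, we have $\Omega(0)=g(Y)$. Thus $\eta\circ\Phi_t=g(Y)-g(y\circ\Phi_t)$, and $\|\eta\|_\infty\le Ce^{-\mu t}$.

Let $\tilde u$ be the velocity of $\eta$, and put $m(t)=\int_0^t\|A\|_\infty$. We use the standard estimates

$$\|\nabla\tilde u\|_\infty\le C\|\eta\|_\infty\log\big(e+\|\eta\|_{C^\alpha}/\|\eta\|_\infty\big),\qquad \|\Omega(t)\|_{C^\alpha}\le Ce^{m(t)}.$$

They give $\|\nabla\tilde u\|_\infty\le Ce^{-\mu t}(1+t+m)$, and so $m'\le C+Ce^{-\mu t}m$. Hence $m\le Ct$. After decreasing $\mu$, the entry $A_{12}$ is bounded and the other entries of $A$ are $O(e^{-\mu t})$.

Let $f_1,f_2$ be the rows of $\nabla\Phi_t$. For $0<\delta<1$,

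$$\frac d{dt}\big(\delta|f_1|+|f_2|\big)\le C\big(\delta+\delta^{-1}e^{-\mu t}\big)\big(\delta|f_1|+|f_2|\big).$$

Taking $\delta$ small gives $|\nabla\Phi_t|\le Ce^{\mu t/3}$. Then $|\dot f_2|\le Ce^{-2\mu t/3}$, so $Y\in C^1$ and $f_2=\nabla Y+O(e^{-2\mu t/3})$. Since $\det\nabla\Phi_t=1$, this says that $(\nabla\Phi_t)^{-1}e_1=\zeta+O(e^{-2\mu t/3})$. Multiplying by $\nabla\Phi_t$ completes the proof. $\Box$

For a solution on $W^u(g)$ we put $s(t)=Y\circ\Phi_t^{-1}$. This is a $C^1$ submersion onto $\mathbb R/H\mathbb Z$, and

$$\Omega=g(s),\qquad (\nabla\Phi_t\,\zeta)\circ\Phi_t^{-1}=(s_y,-s_x).$$

By the lemma, $s(t)-y\to0$ in $C^1$ as $t\to-\infty$. So the level sets of $s$, which we call *fibers*, are graphs over the horizontal circle for very negative $t$. They are transported by the flow, and so each is at all times a simple closed curve homotopic to that circle. Like $y$, the map $s$ pushes area forward to $l\,ds$. With $\sigma$ denoting arclength, the coarea formula gives

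$$dX=\frac{d\sigma\,ds}{|\nabla s|},\qquad \oint\frac{d\sigma}{|\nabla s|}=l\quad\text{on every fiber}. \tag{II.1}$$

**Definition II.2 (The Liapunov Function).** For a solution on $W^u(g)$, let $\tau=(s_y,-s_x)/|\nabla s|$. Let $\theta$ be its continuous argument on $\mathbb R\times\mathbb T^2$ which tends uniformly to $0$ as $t\to-\infty$. Put

$$\Lambda(t)=\int\Omega\,\theta\,dX=\int_{-\infty}^tD(t')\,dt'. \tag{II.2}$$

The second equality is (I.2).

## III. The Nonexistence of Figure Eights

**Lemma III.1.** *If a solution on $W^u(g)$ has $D\equiv0$, then it is stationary.*

Proof: The vector $\xi=\nabla\Phi_t\,\zeta$ satisfies $\dot\xi=A\xi=0$, so $\xi\equiv e_1$. Therefore $\partial_xu=Ae_1=0$, and (I.1) gives $\partial_t\Omega=0$. $\Box$

**Theorem III.1 (Nondegeneracy Theorem).** *Let $g_-$ and $g_+$ be shear flows, in the same or in different directions. Suppose that $g_-$ is not constant on any interval. Then every solution on $W^u(g_-)\cap W^s(g_+)$ is stationary.*

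Proof: Lemma II.1 gives $Y_\pm$ and $\zeta_\pm$ with

$$g_-(Y_-)=\Omega(0)=g_+(Y_+).$$

The set where $g_-'(Y_-)\ne0$ is dense, because $Y_-$ is a submersion. Differentiating shows that $\zeta_+$ is parallel to $\zeta_-$ on this set. By continuity, $\zeta_+=\lambda\zeta_-$ everywhere, with $\lambda$ continuous and nowhere zero.

As $t\to+\infty$, the vector $\nabla\Phi_t\,\zeta_+$ converges uniformly to a constant unit vector. Hence so does the direction $\tau$ of $\nabla\Phi_t\,\zeta_-$. Therefore $\theta$ converges uniformly to a continuous function with values in a discrete set, that is, to a constant $\theta_\infty$. By (II.2),

$$\int_{-\infty}^{\infty}D\,dt=\theta_\infty\int\Omega(0)\,dX=0.$$

Since $D$ is continuous and nonnegative, Lemma III.1 applies. $\Box$

## IV. Escape to Infinity: A Level Curve Study

In this section $g$ is a Morse function, and $\Omega$ lies on $W^u(g)$. Constants depend only on $g$ and on the torus. We shall bound $\Lambda$ by a power of its own derivative.

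**Lemma IV.1.** $\|\nabla u_2\|_2^2\le C\|\nabla\Omega\|_\infty^{3/2}D^{1/4}$.

Proof: We have $\Delta u_2=\Omega_x=g'(s)s_x$, and $s_x\,d\sigma/|\nabla s|=-dy$ along fibers. By (II.1),

$$\|\nabla u_2\|_2^2=\int g'(s)\oint u_2\,dy\,ds.$$

Let $o(s)$ be the oscillation of $u_2$ on the fiber. Since $\oint dy=0$, the inner integral is at most $o(s)$ times the length of the fiber in absolute value. By (II.1),

$$|g'(s)|\cdot\text{length}=\oint|\nabla\Omega|\frac{d\sigma}{|\nabla s|}\le l\|\nabla\Omega\|_\infty. \tag{IV.1}$$

Thus $\|\nabla u_2\|_2^2\le l\|\nabla\Omega\|_\infty\int o\,ds$. Now $o\le C$ and $o\le\oint|A\tau|\,d\sigma$. The latter gives

$$\int|g'|\,o\,ds\le\int|\nabla\Omega||A\tau|\,dX\le C\|\nabla\Omega\|_\infty D^{1/2}.$$

The set $\{|g'|<\delta\}$ has measure at most $C\delta$. So $\int o\,ds\le C\delta+C\delta^{-1}\|\nabla\Omega\|_\infty D^{1/2}$ for every $\delta>0$. Optimize in $\delta$. $\Box$

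**Lemma IV.2.** *At every time, $\theta$ vanishes somewhere on every fiber.*

Proof: We use the chord argument from the proof of the Umlaufsatz. Lift the fiber to a curve $\gamma_t$ in $\mathbb R^2$ with a material parameter $z$, so that $\gamma_t(z+1)=\gamma_t(z)+(l,0)$. For $z<z'\le z+1$, consider the direction of $\gamma_t(z')-\gamma_t(z)$, and extend it to $z'=z$ by the tangent. It has a continuous argument $\vartheta(t,z,z')$ which vanishes for $z'=z+1$. For very negative $t$ all chords point to the right, so $\vartheta(t,z,z)=\theta$. By continuity this holds for all $t$.

Let $z_0$ be a highest point of $\gamma_t$. Chords starting at $z_0$ have $\sin\vartheta\le0$, so $\vartheta(t,z_0,z_0)\in[-\pi,0]$. Chords ending at $z_0$ have $\sin\vartheta\ge0$, so $\vartheta(t,z_0,z_0)\in[0,\pi]$. $\Box$

The curvature of a fiber is $\pm\nabla^2\Omega(\tau,\tau)/|\nabla\Omega|$, and the denominator vanishes on the critical fibers. The next lemma compensates for this. We write $b_-=\max(-b,0)$.

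**Lemma IV.3.** *Let $f\in H^3(\mathbb T^2)$, and let $G$ be the Hardy–Littlewood maximal function of $|\nabla^3f|$. For almost every $X$, if $f\ge0$ on the ball $B(X,\rho_0)$ with $\rho_0\le1$, then for all unit vectors $e$,*

$$\big(\nabla^2f(X)(e,e)\big)_-\le C\rho_0^{-2}f(X)+Cf(X)^{1/3}G(X)^{2/3}.$$

Proof: Let $\Pi$ be the second order Taylor polynomial of $f$ at $X$. By Taylor's formula in integral form, the mean of $|f-\Pi|$ over $B(X,\rho)$ is at most $C\rho^3G(X)$. (Mollify $f$, and take $X$ to be a Lebesgue point of $\nabla^2f$.) Since $W^{3,1}\subset L^\infty$ in two dimensions, the supremum obeys the same bound. For $\rho\le\rho_0$,

$$0\le f(X+\rho e)+f(X-\rho e)\le 2f(X)+\rho^2\nabla^2f(X)(e,e)+C\rho^3G(X).$$

Divide by $\rho^2$ and optimize in $\rho$. $\Box$

**Theorem IV.1 (Escape Theorem).** *Let $g$ be a Morse function. Every nonstationary $H^3$ solution on $W^u(g)$ satisfies*

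$$\int_0^\infty\|\Omega(t)\|_{H^3}^{-19}\,dt<\infty,\qquad \lim_{t\to+\infty}\|\Omega(t)\|_{H^3}=\infty.$$

Proof: Put $M=\|\Omega(t)\|_{H^3}\ge c$. Since $\Omega$ is bounded, interpolation gives $\|\nabla\Omega\|_\infty\le CM^{1/2}$.

For a given fiber, let $s_*$ be a critical point of $g$ nearest to its label $s$. Put $f=\pm(g(s_*)-\Omega)$, with the plus sign at a maximum and the minus sign at a minimum. On the fiber, $0\le f\le Cg'(s)^2$. Along a path starting on the fiber, $f$ can become negative only after $s$ has passed a neighboring critical point. This requires $\Omega$ to vary by a fixed amount. Hence $f\ge0$ within distance $\rho_0=cM^{-1/2}$ of the fiber. Lemma IV.3 gives, almost everywhere,

$$J:=\frac{(\nabla^2f(\tau,\tau))_-}{|g'(s)|}\le CM+C|g'(s)|^{-1/3}G^{2/3}.$$

Here $\|G\|_2\le CM$, and $|g'(s)|^{-1/3}$ has a fixed finite $L^{12/5}$ norm. By Hölder's inequality,

$$\|J\|_{4/3}\le CM. \tag{IV.2}$$

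On almost every fiber, $\nabla\Omega$ is absolutely continuous and obeys the chain rule; this follows by mollification and (II.1). Differentiating $\tau\cdot\nabla\Omega=0$ gives $\partial_\sigma\theta=\pm\nabla^2f(\tau,\tau)/|\nabla\Omega|$, with a fixed sign on each fiber.

Let $\Theta(\theta)=\int_0^\theta|\sin z|\,dz$. On a fiber, $\Theta(\theta)$ is periodic, and it has a zero by Lemma IV.2. Its maximum modulus is therefore at most its total increase, which equals its total decrease. Thus

$$\max|\Theta(\theta)|\le\oint|\sin\theta|\,J\,\frac{d\sigma}{|\nabla s|}.$$

We have $|\theta|\le C|\sin\theta|+C|\Theta(\theta)|$, and $\Omega$ is constant on fibers. So (II.1) and (IV.2) give

$$\Lambda\le C\int|\Omega\sin\theta|\,(1+J)\,dX\le CM\|\Omega\sin\theta\|_4\le CM\|\Omega\sin\theta\|_2^{1/2}.$$

Since $D\le\|\Omega\|_2^2$, inequality (I.3) and Lemma IV.1 give $\|\Omega\sin\theta\|_2\le CM^{3/8}D^{1/8}$. As $D=\Lambda'$, we arrive at

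$$\Lambda^{16}\le CM^{19}\Lambda'. \tag{IV.3}$$

By Lemma III.1, $\Lambda(t_0)>0$ for some $t_0$. Integrating (IV.3) yields

$$\int_{t_0}^\infty M^{-19}\,dt\le C\Lambda(t_0)^{-15}.$$

The usual energy estimate $|\dot M|\le CM^2$ shows that $1/M$ is uniformly Lipschitz in time. Hence $1/M\to0$. $\Box$

**Remark IV.1.** In particular $\|\Omega(t)\|_{H^3}\ge t^{1/19}$ for all $t\ge1$ outside a set of finite logarithmic measure. We have not tried to optimize the exponent.

## V. The Kolmogorov Flow: An Unstable Disk Study

Let $\Omega^*=\Gamma e^{ip\cdot X}+\mathrm{c.c.}$, where $\Gamma\ne0$ and $p$ is a primitive vector of the dual lattice. This covers the example $p=(1,1)$ of [1] and the flow $\Gamma\cos x_1$ of [2]. After a rotation, a translation and scalings, $p=(0,1)$ and $\Omega^*=\cos y$. Since $p$ is primitive, every wave vector $k\ne0,\pm p$ with $|k|\le1$ has $k_1\ne0$.

Let $R=1+\Delta^{-1}$, with symbol $1-|k|^{-2}$. The form

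$$I(\Omega)=\langle R\Omega,\Omega\rangle=\|\Omega\|_2^2-\|u\|_2^2$$

is conserved. Up to sign, it is the invariant used in [1].

**Definition V.1.** Let $\mathcal I$ be the invariant set of continuous vorticities with $|\Omega|\le1$, $\|\Omega\|_2=\|\cos y\|_2$ and $I(\Omega)=0$. Let $\mathcal K=\{\cos(y-y_0)\}$, and let $d$ be the $L^2$ distance from $\Omega$ to $\mathcal K$.

A solution which tends to $\Omega^*$ in $L^2$ at either end lies in $\mathcal I$. Let $P_0$ and $P_-$ be the projections onto the modes with $|k|=1$ and $|k|<1$. Write

$$\Omega=b+r,\qquad b=P_0\Omega=B\cos(y-y_0)+h,\qquad a=\|P_-\Omega\|_2,$$

where $B\ge0$ and $h$ contains the modes on the unit circle other than $\pm p$. On $\mathcal I$, the relation $I=0$ gives

$$\|r\|_2\le Ca. \tag{V.1}$$

With $\{f,f'\}=f_xf'_y-f_yf'_x$, equation (I.1) reads

$$\partial_t\Omega=-\{Rr,b\}-\{\Delta^{-1}r,r\}. \tag{V.2}$$

So each Fourier coefficient of a solution in $\mathcal I$ satisfies $|\dot\omega_k|\le C_ka$.

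**Lemma V.1.** *On $\mathcal I$ we have $d\le C\|u_2\|_2$. If $d$ is small enough, then also $\|h\|_2\le C\|r\|_\infty$.*

Proof: By Parseval's identity, $0\le1-B\le C(\|h\|_2^2+\|r\|_2^2)$. Hence $d\le C(\|h\|_2+a)$. This is at most $C\|u_2\|_2$, since it involves finitely many modes, all with $k_1\ne0$.

Translate so that $y_0=0$. The bound $|\Omega|\le1$ on the circles $y=0$ and $y=\pi$ gives

$$N(h):=\max_{y=0}h+\max_{y=\pi}(-h)\le2(1-B+\|r\|_\infty).$$

Since $h$ has mean zero on both circles, $N(h)\ge0$, with equality only if $h$ vanishes on both. For a given $k_1$, the function $h$ contains either at most one mode or the two modes $k_2=\pm\frac12$. In each case its values on the two circles determine the coefficients. By finite dimensionality,

$$\|h\|_2\le CN(h)\le C\big(\|h\|_2^2+\|r\|_\infty\big).$$

As $\|h\|_2\le d$, the second claim follows. $\Box$

We use the following theorem of Pontryagin [18]. Let $R$ be a bounded, invertible, self-adjoint operator on a complex Hilbert space, whose negative spectral subspace has finite dimension $\kappa$. Then every bounded operator which is skew for the form $\langle R\,\cdot,\cdot\rangle$ has a $\kappa$-dimensional invariant subspace on which the form is nonpositive.

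**Lemma V.2.** *Let $r(t)$, $t\in\mathbb R$, be bounded in $L^2$ and satisfy $P_0r=0$ and*

$$\partial_tr=Lr:=(1-P_0)(\sin y\,\partial_xRr).$$

*If $I(r(0))\le0$, then $r=0$.*

Proof: As in [1], the equation and the form $I$ split over the classes $\{\hat k+np:n\in\mathbb Z\}$. It suffices to show, in each class, that $I>0$ on nonzero bounded solutions. This is clear if the class misses the open unit disk. Otherwise $k_1\ne0$. On the range of $1-P_0$ in this class, $R$ is invertible and $L$ is bounded and skew for $\langle R\,\cdot,\cdot\rangle$.

We claim that $L$ has no eigenvalue $\lambda=-ik_1c$ with $c$ real. Let $r$ be a solution of $Lr=\lambda r$.

If $c=0$, the coefficients $z_n$ of $Rr$ satisfy $z_{n-1}=z_{n+1}$ whenever $|\hat k+np|\ne1$. There are at most two exceptional indices, and if there are two they are consecutive. Since $z\in\ell^2$, it follows that $z=0$.

If $c\ne0$, put $\eta=r+\lambda^{-1}P_0(\sin y\,\partial_xRr)$, so that $\lambda\eta=\sin y\,\partial_xR\eta$. Write $\Delta^{-1}\eta=\varphi(y)e^{ik_1x}$ and $v=\sin y+c$. Then $\varphi\in H^2_{loc}$ solves Rayleigh's equation

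$$v(\varphi''-k_1^2\varphi)+\varphi\sin y=0.$$

At a zero of $v$ we have $\sin y\ne0$, so square integrability of $\varphi''$ forces $\varphi=0$ there. Following Howard [19], put $\chi=\varphi/v$. Then $(v^2\chi')'=k_1^2v^2\chi$. The quantity

$$v^2\chi'\bar\chi=\varphi'\bar\varphi-v'|\varphi|^2/v$$

is periodic, and tends to $0$ at the zeros of $v$. Integrate between consecutive zeros, or over a period if there are none. We get $\int v^2(|\chi'|^2+k_1^2|\chi|^2)\,dy=0$, so $r=0$. This proves the claim.

Let $\mathcal N$ be the subspace given by Pontryagin's theorem. By the claim, it is spanned by vectors $n$ such that $e^{tL}n\to0$ in one time direction. For a bounded solution $r(t)$, the constant $\langle Rr(t),e^{tL}n\rangle$ must then vanish. If $I(r(0))\le0$, the form is nonpositive on $\mathcal N+\mathbb C\,r(0)$. No nonpositive subspace has dimension larger than $\kappa$, so $r(0)\in\mathcal N$. But $\mathcal N$ contains no nonzero bounded solution. $\Box$

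**Lemma V.3 (Passage Lemma).** *There are $\epsilon_0,\mu,C>0$ with the following property. If a solution in $\mathcal I$ has $d\le\epsilon_0$ on an interval $\mathcal J$, then*

$$a(t)\le Ce^{-\mu\,\mathrm{dist}(t,\partial\mathcal J)},\qquad t\in\mathcal J.$$

*If $\mathcal J$ is a half-line, the solution converges exponentially in $L^2$ to a point of $\mathcal K$.*

Proof: We claim that there are $\epsilon_0$ and $T_0$ such that $d\le\epsilon_0$ on $[-T_0,T_0]$ implies $a(0)\le\frac12\max_{[-T_0,T_0]}a$. Iterating the claim gives the estimate.

If the claim fails, there are solutions $\Omega_n$ with $d_n\le1/n$ on $[-n,n]$ and $a_n(0)>m_n/2$, where $m_n=\max_{[-n,n]}a_n\le1/n$. By (V.1) and (V.2), the functions $r_n/m_n$ are bounded in $L^2$, and each of their Fourier coefficients is uniformly Lipschitz in time. Also $|\dot b_n|\le Cm_n$. Along a subsequence, $b_n$ converges locally uniformly to a constant element of $\mathcal K$, which we may take to be $\cos y$, and $r_n(t)/m_n$ converges weakly to some $r(t)$ for every $t$.

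By (V.2), $r$ is a bounded solution of $\partial_tr=Lr$. Since $P_-$ has finite rank, $\|P_-r(0)\|_2\ge\frac12$ and $I(r(0))\le0$. This contradicts Lemma V.2.

On a half-line, $r$ and $\dot b$ decay exponentially. So $\Omega$ converges exponentially to some $b_\infty\in\mathcal I$ in the range of $P_0$. If $\epsilon_0$ is small, Lemma V.1 shows that $b_\infty$ has $h=0$. Hence $b_\infty\in\mathcal K$. $\Box$

**Theorem V.1 (Non-Return Theorem).** *Let $p$ be primitive. There is $c_0>0$ such that every nonstationary solution with $\Omega(t)\to\Omega^*$ in $L^2$ as $t\to-\infty$ lies on $W^u(\Omega^*)$ and satisfies*

$$\limsup_{t\to+\infty}\|u_2(t)\|_2\ge c_0.$$

*In particular, $\Omega(t)$ does not converge weakly to $\Omega^*$, to $-\Omega^*$, or to any other function of $y$.*

Proof: By Lemma V.3, the solution lies on $W^u(\Omega^*)$. If $d\le\epsilon_0$ for all large $t$, it also lies on the stable manifold of a point of $\mathcal K$, contrary to Theorem III.1. Therefore

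$$d(t)>\epsilon_0\quad\text{for arbitrarily large }t. \tag{V.3}$$

Lemma V.1 gives the lower bound. The last assertion follows because weak convergence of $\Omega$ implies strong convergence of $u$. $\Box$

**Corollary V.1.** *The Heteroclinics Conjecture is false for every linearly unstable Kolmogorov flow with a primitive wave vector, and for every $\ell\ge3$.*

**Remark V.1.** Such a flow is linearly unstable as soon as the open disk $|k|<|p|$ contains a nonzero lattice point [6]. This also follows from the proof of Lemma V.2, since then $\mathcal N\ne0$ and the point spectrum is symmetric under $\lambda\mapsto-\lambda$ [1].

## VI. The Growth of the Vorticity Gradient: A Two-Particle Study

**Theorem VI.1 (Gradient Growth Theorem).** *Every solution as in Theorem V.1 satisfies*

$$\sup_{t\ge0}\|\nabla\Omega(t)\|_\infty=\infty.$$

The growth of $\Lambda$ does not imply this directly, because a Lipschitz function can have level curves which wind arbitrarily often at small scales. We shall transfer the winding to pairs of particles at a definite distance, where it is bounded.

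By Lemma II.1, $\Omega=\cos s$ is of class $C^1$. Throughout this section we assume, for a contradiction, that $\|\nabla\Omega(t)\|_\infty\le K$ for $t\ge0$. Then $u$ is bounded in $C^{1,1/2}$, and $\partial_t\Omega$ is bounded. Constants may depend on $K$. Particles are lifted to $\mathbb R^2$.

Call an integer $n\ge0$ *active* if $d>\epsilon_0$ somewhere on $[n,n+1]$. By (V.3) there are infinitely many. Fix an integer $q\ge1$, and let $t_j$ be the $(jq+1)$-th active integer. We call $[t_j,t_{j+1}]$ the $j$-th *block*. Let $w_j(P)$ be the increment over this block of $\theta$ along the particle $P$. Let $w_j(P,Q)$ be the increment of the argument of the chord $Q(t)-P(t)$.

**Lemma VI.1.** *There are $c_1,C_1>0$, independent of $q$ and $j$, such that*

$$\int\Omega(0,P)\,w_j(P)\,dP\ge c_1q,\qquad |w_j(P)|\le C_1q,\qquad |w_j(P,Q)|\le C_1q.$$

Proof: Lemmas IV.1 and V.1 give $D\ge cd^8$. Since $d$ is Lipschitz in time, $\int_n^{n+1}D\ge c_1$ for active $n$. The first inequality follows from (I.2).

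A block consists of $q$ active unit intervals and at most $q$ intervals on which $d\le\epsilon_0$. On a unit interval, all angles change by a bounded amount. It remains to bound the change on an interval $\mathcal J$ of the second kind, whatever its length.

Write $u=(\bar u(t,y),0)+\tilde u$, where $\bar u$ is the horizontal average of $u_1$. Interpolation with the Lipschitz bound gives $\|r\|_\infty\le Ca^{1/2}$. By Lemma V.1, $\|\operatorname{curl}\tilde u\|_2\le Ca^{1/2}$. Interpolating again and using Lemma V.3, we obtain $\|\nabla\tilde u\|_\infty\le Ce^{-\mu\,\mathrm{dist}(t,\partial\mathcal J)}$. So the argument $w$ of any chord or material vector satisfies

$$|\dot w|\le C_0\sin^2w+Ce^{-\mu\,\mathrm{dist}(t,\partial\mathcal J)}.$$

On the first half of $\mathcal J$, measure $t$ from the left endpoint, and put $c=1/(2C_0)$. For $t$ larger than a fixed $T_1$ we have $C_0c^2t^{-2}+Ce^{-\mu t}<ct^{-2}$. Then $w$ cannot cross a curve $m\pi-c/t$ upward, nor a curve $m\pi+c/t$ downward, for any $m\in\mathbb Z$. Hence $w$ changes by a bounded amount on the first half. Reversing time treats the second half. $\Box$

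**Lemma VI.2 (Long Blocks Are Rare).** *For fixed $q$, the upper density of $\{j:t_{j+1}-t_j>T\}$ tends to $0$ as $T\to\infty$.*

Proof: We claim that for every $m$ there is $T_m$ such that every active $n\ge T_m$ has at least $m$ active integers within distance $T_m$.

Otherwise there are active $n_i\ge i$ with fewer than $m$ active integers within distance $i$. A subsequence of $\Omega(n_i+\cdot)$ converges locally uniformly to a solution in $\mathcal I$ with Lipschitz vorticity. This limit has $d\le\epsilon_0$ outside finitely many unit intervals, and $\max_{[0,1]}d\ge\epsilon_0$. By Lemma V.3 it converges exponentially to points of $\mathcal K$ at both ends. By Theorem III.1 it is stationary, so $d\equiv0$. This contradiction proves the claim.

Consequently, apart from finitely many exceptions, two gaps longer than $T_m$ between consecutive active integers are separated by at least $m$ active integers. A block longer than $qT_m$ contains such a gap. So these blocks have upper density at most $q/m$. $\Box$

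**Lemma VI.3.** *Let $0<\eta<1$. There is $C_2=C_2(K,\eta)$ with the following property. If $\Omega(P)\ne\Omega(Q)$ and $|\Omega(Q)|\le1-\eta$, then $Q(t)-P(t)$ has a continuous argument $W(t)$ with*

$$|W(t)|\le\frac{C_2}{\min(1,|Q(t)-P(t)|)},\qquad t\ge0.$$

Proof: Let $\gamma(\sigma)$ be the lifted fiber through $Q(t)=\gamma(0)$, parametrized by arclength in the direction $\tau$. It avoids $P(t)$. Consider the continuous argument of $\gamma(\sigma)-P(t)$ which tends to $0$ as $\sigma\to+\infty$, and let $W(t)$ be its value at $\sigma=0$. This is continuous in $t$.

By (IV.1), one period of $\gamma$ has bounded length. So there is a parameter interval of bounded length before which $\gamma$ lies at least one unit to the left of $P(t)$, and after which it lies at least one unit to the right. On each of these two tails, the argument changes by less than $\pi$.

What remains of $\gamma|_{[0,\infty)}$ is a simple arc of length at most $C$. Its endpoints are at distance at least $\rho=\min(1,|Q(t)-P(t)|)$ from $P(t)$. At most $C/\rho$ of its components in $B(P(t),\rho)$ reach $B(P(t),\rho/2)$. Each of these is a simple crosscut of the disk, and so changes the argument by less than $2\pi$. On the rest of the arc, the argument changes at rate at most $2/\rho$. $\Box$

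**Lemma VI.4.** *Let $(x_j)_{j\ge0}$ be bounded, with $\limsup_n n^{-1}\sum_{j<n}x_j>1$. Then there are $L_0$ and $\delta>0$ such that, for every $L_1$, the following set has upper density at least $\delta$: the set of $j$ such that $\sum_{i\in\mathcal J}x_i>|\mathcal J|$ for every integer interval $\mathcal J\ni j$ with $L_0\le|\mathcal J|\le L_1$.*

Proof: Extend the sequence by zero to negative indices. Let $\nu$ be a weak limit of the empirical measures of its shifts, along a subsequence realizing the upper limit. Then $\nu$ is shift invariant and $\int x_0\,d\nu>1$.

By Birkhoff's theorem, the forward and backward averages converge almost everywhere to a common limit, which exceeds $1$ on a set of positive measure. So for some $L_0$, the sequences satisfying the inequality for all $\mathcal J\ni0$ with $|\mathcal J|\ge L_0$ form a set of measure $\delta>0$. Imposing it only for $|\mathcal J|\le L_1$ gives a larger set, which is open. The conclusion follows from weak convergence. $\Box$

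**Proof of Theorem VI.1.** We first select a particle. Choose $\eta>0$, independent of $q$, so that $\{|\Omega|>1-2\eta\}$ has area at most $c_1/(2C_1)$. By Lemma VI.1 and Fatou's lemma, there is a particle $P$ with $|\Omega(P)|\le1-2\eta$ and

$$\limsup_n\frac1n\sum_{j<n}\Omega(P)w_j(P)\ge c_2q,$$

where $c_2>0$ is independent of $q$. If $\Omega(P)<0$, reverse the sign of all angles in what follows. Since $|\Omega(P)|\le1$, we then have $\limsup_n n^{-1}\sum_{j<n}w_j(P)\ge c_2q$. Fix $q$ with $c_2q>2\pi+2$.

For $T>0$ put

$$x_j=\begin{cases}w_j(P)-2\pi,&t_{j+1}-t_j\le T,\\ -C_1q,&\text{otherwise}.\end{cases}$$

By Lemma VI.2 we can fix $T$ so that Lemma VI.4 applies to $(x_j)$. Let $L_0$ and $\delta$ be the resulting constants.

There is $\rho_0\in(0,1)$ such that

$$0<|Q(t_j)-P(t_j)|\le\rho_0\quad\Longrightarrow\quad w_j(P,Q)\ge x_j. \tag{VI.1}$$

For long blocks this is Lemma VI.1. On a block of length at most $T$, the $C^{1,1/2}$ bound on $u$ shows that the chord differs from a solution of $\dot\xi=A(t,P(t))\xi$ by a relative error $O_T(\rho_0^{1/2})$. Two nonzero solutions of this linear equation turn through angles which differ by less than $\pi$. This proves (VI.1).

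We now choose four constants, in order.

1. Choose an integer $L\ge L_0$ with $L\ge2C_2/\rho_0+C_1q$.
2. By Lemma VI.2, choose $T'$ so that the indices $j$ with $t_{j+L}-t_{j-L}\le T'$ have lower density greater than $1-\delta$.
3. Choose $\rho_1\le\eta/K$ so small that particles at distance at most $\rho_1$ remain within distance $\rho_0$ for time $T'$, both forward and backward, as long as $t\ge0$.
4. The area of $\{|\Omega-\text{const}|<\epsilon\}$ tends to zero with $\epsilon$, uniformly in time and in the constant. So there is $\epsilon\in(0,K)$ such that $\Omega$ differs from $\Omega(P)$ by at least $\epsilon$ somewhere in $B(P(t),\rho_1)$, for every $t$. Choose an integer $L'\ge\max(L,2C_2K/\epsilon)$.

Take an index $j>L'$ which satisfies the condition in item 2 and the conclusion of Lemma VI.4 with $L_1=2L'+1$. At time $t_j$, take a particle $Q$ as in item 4. Then $|\Omega(Q)|\le1-\eta$, and $|Q(t)-P(t)|\ge\epsilon/K$ for all $t\ge0$.

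Let $\mathcal J=[i_1,i_2]$ be the largest integer interval in $[j-L',j+L']$ which contains $j$ and on which $|Q(t_i)-P(t_i)|\le\rho_0$. By item 3, $|\mathcal J|>L$. By Lemma VI.4 and (VI.1),

$$|\mathcal J|<\sum_{i\in\mathcal J}x_i\le|W(t_{i_2+1})|+|W(t_{i_1})|. \tag{VI.2}$$

Suppose that $\mathcal J$ reaches an endpoint of $[j-L',j+L']$. Then $|\mathcal J|>L'$, while Lemma VI.3 bounds the right side of (VI.2) by $2C_2K/\epsilon\le L'$.

Otherwise the two particles are more than $\rho_0$ apart at both $t_{i_1-1}$ and $t_{i_2+1}$. Lemmas VI.1 and VI.3 then bound the right side by $2C_2/\rho_0+C_1q\le L$.

Both cases contradict (VI.2). $\Box$

## VII. Conclusion

The unstable manifold of a shear flow without flat pieces does not close up into a figure eight. The level curves of the vorticity accumulate a weighted winding which cannot decrease, and which would have to vanish at the end of a connecting orbit. For Morse profiles this drives every nontrivial orbit to infinity in $H^3$. For Kolmogorov flows with a primitive wave vector, the invariant $I$ turns the same obstruction into a statement in the energy norm, and the vorticity gradient is unbounded on every nontrivial orbit.

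Several questions remain open. For other shear flows, including Kolmogorov flows with a nonprimitive wave vector, our results cover only orbits which converge exponentially in the past. We obtain no rate in Theorem VI.1, and we do not know whether the upper limit in Theorem V.1 can be replaced by a lower limit. We also do not know whether these orbits fail to be precompact in $L^2$, or what happens on the unstable manifolds of steady states with vortices.
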